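\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Kvbar}{\overline{K_v}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

\title{A determinant proof of the Frey--Mazur theorem for\\
semistable elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

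\begin{abstract}
Let $K$ be the function field of a curve over an arbitrary field. Sajadi proved that two nonisotrivial semistable elliptic curves over $K$ are isogenous once their $N$-torsion modules are isomorphic for a large enough $N$ prime to the characteristic. We give a short proof from Szpiro's inequality, the Tate curve, and the product formula applied to a determinant. The resulting bound on $N$ is explicit, polynomial in the genus, and independent of the characteristic.
\end{abstract}

\section{Introduction}

The Frey--Mazur conjecture, which goes back to a question in \cite{Maz78}, says that an elliptic curve can be recovered up to isogeny from the Galois action on its torsion of one large level. Two results are known over function fields of curves. Over the complex numbers, Bakker and Tsimerman \cite{BT16} used hyperbolic geometry to prove it for nonisotrivial curves and prime levels, with a bound in terms of the gonality of the base. Over an arbitrary constant field, Sajadi \cite[Thm~1.1]{Saj26} recently proved it for nonisotrivial semistable curves and all levels prime to the characteristic, with an inexplicit bound in terms of the genus and the characteristic. This article gives an elementary proof of Sajadi's theorem.

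Throughout, $k$ is a field and $p$ is its characteristic exponent, so that $p=1$ in characteristic zero. We let $K=k(B)$, where $B/k$ is a smooth projective geometrically integral curve, and we write $G_K=\Aut(\Kbar/K)$. An elliptic curve $E/K$ is \emph{nonisotrivial} when $j_E\notin\kbar$, and \emph{semistable} when it has no place of additive reduction.

\begin{theorem}\label{thm:main}
Suppose that $B$ has genus at most $b$, and put $M=48(b+1)$. Let $E$ and $F$ be nonisotrivial semistable elliptic curves over $K$. If there is an isomorphism of $G_K$-modules
\[
 \phi:E[N]\xrightarrow{\sim}F[N]
\]
with $(N,p)=1$ and $N>10^8M^{14}$, then $E$ and $F$ are isogenous over $K$.
\end{theorem}

Thus the constant $C(b,p)$ of \cite{Saj26} can be chosen independently of $p$. With an inexplicit factor, the exponent $14$ can be lowered to $7+\varepsilon$; see Remark~\ref{rem:exponent}.

\subsection{Methods of proof}

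We keep the plan of \cite{Saj26}, which has three steps. First, a scalar multiple of $\phi$, taken at a slightly lower level, has a graph that retracts to the diagonal of the skeleton of $E\times F$ at many places. Second, such a graph lies on a curve of bounded degree. Third, this curve forces an isogeny.

The difficulty is in the second step. Sajadi obtains it from a height gap theorem for abelian varieties \cite[Sec~2--5 and 7.3]{Saj26}, which extends the work of Looper and Yap on uniform boundedness of torsion \cite{LY26}. That argument uses Looper's Arakelov--Green functions \cite{Loo24}, equidistribution of Fekete points on Berkovich spaces, toroidal compactifications, and ultralimits. We replace all of this with a direct computation, whose outcome we now state.

Suppose that $k$ is algebraically closed. For a place $v$ of $K$, let $n_{E,v}$ be the order at $v$ of the minimal discriminant of $E$. If the reduction is multiplicative, fix a Tate uniformization $u\mapsto[u]$ of $E$ over $K_v$, with parameter $q$, and define the homomorphism
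\[
 \tau_{E,v}:E(\Kvbar)\longrightarrow\R/\Z,\qquad [u]\longmapsto v(u)/v(q).
\]
For two semistable curves $E$ and $F$, put
\[
 H=\sum_v(n_{E,v}+n_{F,v}),\qquad \Theta=\{0\}\times F+E\times\{0\}.
\]

\begin{definition}
A finite $G_K$-stable subgroup $\Gamma\subset(E\times F)(\Kbar)$ is \emph{diagonal at $v$} if $E$ and $F$ both have multiplicative reduction at $v$ and $\tau_{E,v}(P)=\tau_{F,v}(Q)$ for all $(P,Q)\in\Gamma$. Since $\Gamma$ is $G_K$-stable, this does not depend on the $K$-embedding $\Kbar\to\Kvbar$.
\end{definition}

\begin{theorem}\label{thm:curve}
Let $k$ be algebraically closed, and let $E,F/K$ be nonisotrivial and semistable. Let $\Gamma\subset(E\times F)(\Kbar)$ be a finite $G_K$-stable subgroup of order prime to $p$ that is diagonal at every place of a set $\Sigma$. Let $m\ge3$ be odd and prime to $p$, and assume that
\begin{equation}\label{eq:hypothesis}
 m\sum_{v\in\Sigma}\min(n_{E,v},n_{F,v})\ge 8H.
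\end{equation}
Then $\Gamma$ lies on an effective divisor on $(E\times F)_{\Kbar}$ that is numerically equivalent to $4m^2\Theta$.
\end{theorem}

Here is the idea. Let $z_E$ and $z_F$ be the algebraic versions of the Weierstrass function $\wp'$ on the two curves. We evaluate the $m^4$ functions
\[
 z_E(P+T)\,z_F(Q+T'),\qquad (T,T')\in E[m]\times F[m],
\]
at $m^4$ points $(P,Q)$ of $\Gamma$ and take the determinant. Prime-to-$p$ torsion points are integral, so the determinant has at most $m^4H/4$ poles. At a place of $\Sigma$, a finite Fourier transform of the columns shows that it gains a zero whose order grows like $m^5$. For large $m$ the determinant therefore vanishes.

The first step is Sajadi's argument \cite[Sec~6, 7.1, 7.2]{Saj26}, which we reprove in a form that needs no reduction to prime-power levels or to separable $j$-maps. The use of Szpiro's inequality to find many places with small $n_{E,v}$ goes back to Hindry and Silverman \cite{HS88}. The determinant above is an interpolation determinant in the sense of Laurent \cite{Lau94}, and evaluation determinants also underlie \cite{Loo24}. Gao and Gu \cite{GG26} made the Looper--Yap bounds for rational points explicit by another method, in which bump functions on the skeleton perturb the canonical metric; our Fourier components serve a similar purpose. In the third step we intersect translates of the curve, as is usual in zero estimates \cite{MW81}, and then read the isogeny off the resulting correspondence. This avoids the analysis of stabilizers in \cite[Sec~8.1]{Saj26}. No result from \cite{Saj26,LY26,Loo24,GG26} is used in the proofs.

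\subsection*{Outline}
Section~\ref{sec:local} records the product formula and the one local estimate that we need. Section~\ref{sec:det} proves Theorem~\ref{thm:curve}. Section~\ref{sec:diagonal} finds the places at which the graph is diagonal. Section~\ref{sec:proof} turns a divisor into an isogeny and completes the proof of Theorem~\ref{thm:main}.

\section{Valuations and Tate curves}\label{sec:local}

In Sections \ref{sec:local}--\ref{sec:diagonal} the field $k$ is algebraically closed. Each completion $K_v$ is then a field $k((\pi))$. We normalize $v(\pi)=1$ and extend $v$ to $\Kvbar$. For $t\in\R/\Z$, let $\|t\|$ denote the distance from $t$ to $0$.

\begin{lemma}\label{lem:product}
Let $\delta\in\Kbar^\times$, and let $c_v$ be real numbers, almost all zero. If $v(\iota\delta)\ge c_v$ for every place $v$ and every $K$-embedding $\iota:\Kbar\to\Kvbar$, then $\sum_vc_v\le0$.
\end{lemma}

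\begin{proof}
The norm of $\delta$ from $K(\delta)$ to $K$ is a product of $[K(\delta):K]$ conjugates of $\delta$, possibly repeated. Its order at $v$ is thus at least $[K(\delta):K]c_v$, and its divisor has degree zero.
\end{proof}

Let $E/K$ be nonisotrivial and semistable, so that $n_{E,v}=\max(0,-v(j_E))$. Choose a Weierstrass equation $y^2+a_1xy+a_3y=x^3+\cdots$ for $E$ and a fourth root of its discriminant $\Delta$, and set
\[
 z_E=\frac{2y+a_1x+a_3}{\Delta^{1/4}}\in\Kbar(E).
\]
A change of Weierstrass coordinates multiplies $2y+a_1x+a_3$ by $\lambda^3$ and $\Delta$ by $\lambda^{12}$ for some constant $\lambda$. Hence $z_E$ is independent of the choices, up to a fourth root of unity. It is regular away from the origin, where it has a pole of order $3$ if $p\ne2$. If $p=2$ the pole has order $2$, because $a_1^{12}/\Delta=j_E\neq0$.

If $n_{E,v}>0$, then $E$ is isomorphic over $K_v$ to a Tate curve $y^2+xy=x^3+a_4(q)x+a_6(q)$, where $q\in K_v$ and $v(q)=v(\Delta(q))=n_{E,v}$. The uniformization $\Kvbar^\times/q^\Z\to E(\Kvbar)$ is a Galois-equivariant isomorphism \cite[App~C, Thm~14.1]{Sil09}. Tate's series for $x$ and $y$ \cite[Chap~V, Thm~3.1]{Sil94} give
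\[
 (2y+x)([u])=\sum_{l\in\Z}\theta(q^lu),\qquad \theta(t)=\frac{t(1+t)}{(1-t)^3}.
\]
Since $\theta(t)=\sum_{i\ge1}i^2t^i$ for $v(t)>0$ and $\theta(t^{-1})=-\theta(t)$, this becomes
\begin{equation}\label{eq:laurent}
 (2y+x)([u])=\sum_{i\ne0}\frac{i^2u^i}{1-q^i}\qquad\text{for }0<v(u)<v(q).
\end{equation}

\begin{lemma}\label{lem:local}
Put $n=n_{E,v}$, and let $P\in E(\Kvbar)$ be a nonzero torsion point of order prime to $p$.
\begin{enumerate}
\item[\textup{(a)}] We have $v(z_E(P))\ge-n/4$.
\item[\textup{(b)}] Suppose that $n>0$, that $m$ is prime to $p$, and that $mP\ne0$. For an integer $h$ with $|h|<m/2$, define
\[
 z_{E,h}(P)=\frac1m\sum_{\zeta\in\mu_m}\zeta^{-h}z_E(P+[\zeta]).
\]
Then $v(z_{E,h}(P))\ge-n/4+n\,|h|\,\|\tau_{E,v}(P)\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use an equation that is minimal at $v$, and let $l$ be the order of $P$. Then $x(P)$ is a root of the squared division polynomial $l^2x^{l^2-1}+\cdots$, which has integral coefficients and a unit as leading coefficient \cite[Ex~3.7]{Sil09}. So $x(P)$ is integral, and hence so is $y(P)$. Finally $v(\Delta)=n$.

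(b) If $\tau_{E,v}(P)=0$, apply (a) to each $P+[\zeta]$. Otherwise $P=[u]$ with $0<v(u)<n$. The $i$-th term of \eqref{eq:laurent} has valuation at least $i\,v(u)$ if $i>0$, and at least $|i|(n-v(u))$ if $i<0$. Both bounds are at least $n\,|i|\,\|\tau_{E,v}(P)\|$. Averaging over $\mu_m$ keeps only the terms with $i\equiv h\pmod m$, and these have $|i|\ge|h|$.
\end{proof}

\section{The determinant estimate}\label{sec:det}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Let $\Pi=E[m]\times F+E\times F[m]$, a divisor numerically equivalent to $m^2\Theta$. Consider the matrix
\begin{equation}\label{eq:matrix}
 \bigl(z_E(P+T)\,z_F(Q+T')\bigr),
\end{equation}
whose rows are indexed by the points $(P,Q)\in\Gamma\setminus\Pi$ and whose $m^4$ columns are indexed by the points $(T,T')\in E[m]\times F[m]$. We claim that its columns are linearly dependent over $\Kbar$.

If not, it has a nonzero minor $\delta$ of size $m^4$. Fix a place $v$ and a $K$-embedding $\Kbar\to\Kvbar$, and write $n=n_{E,v}$ and $n'=n_{F,v}$. By Lemma~\ref{lem:local}(a), every entry has valuation at least $-(n+n')/4$. Hence
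\begin{equation}\label{eq:everywhere}
 v(\delta)\ge-\frac{m^4}{4}(n+n').
\end{equation}

Now suppose that $v\in\Sigma$. Let $q,q'$ be the two Tate parameters, and put $R=[q^{1/m}]$ and $R'=[q'^{\,1/m}]$. The column indices can be written uniquely as
\[
 T=[\zeta]+sR,\qquad T'=[\zeta']+s'R',\qquad \zeta,\zeta'\in\mu_m,\quad 0\le s,s'<m.
\]
For each pair $(s,s')$, transform the corresponding $m^2$ columns by the matrix $(m^{-2}\zeta^{-h}\zeta'^{\,-h'})$, where $|h|,|h'|<m/2$. This matrix is invertible and has entries in $k$, so $v(\delta)$ is unchanged. The new columns are indexed by $(s,s',h,h')$, and their entries are
\[
 z_{E,h}(P+sR)\,z_{F,h'}(Q+s'R').
\]
As $\Gamma$ is diagonal at $v$, the coordinates $\tau_{E,v}(P)$ and $\tau_{F,v}(Q)$ have a common value $t$. By Lemma~\ref{lem:local}(b) and the triangle inequality, the valuation of the new entry exceeds $-(n+n')/4$ by at least
\[
 n\,|h|\,\Bigl\|t+\frac sm\Bigr\|+n'|h'|\,\Bigl\|t+\frac{s'}m\Bigr\|
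 \ \ge\ \min(n,n')\,\min(|h|,|h'|)\,\Bigl\|\frac{s-s'}m\Bigr\|.
\]
The right side depends only on the column. We may therefore sum it over the columns to bound the determinant. Since $m$ is odd,
\[
 \sum_{h,h'}\min(|h|,|h'|)=\sum_{i=1}^{(m-1)/2}(2i)^2=\frac{m(m^2-1)}6,
 \qquad
 \sum_{s,s'}\Bigl\|\frac{s-s'}m\Bigr\|=\sum_{i=1}^{(m-1)/2}2i=\frac{m^2-1}4.
\]
For $m\ge3$ the product of these two sums is larger than $m^5/31$. Thus
\begin{equation}\label{eq:gain}
 v(\delta)\ge-\frac{m^4}4(n+n')+\frac{m^5}{31}\min(n,n')\qquad(v\in\Sigma).
\end{equation}
Lemma~\ref{lem:product}, applied to \eqref{eq:everywhere} and \eqref{eq:gain}, gives
\[
 m\sum_{v\in\Sigma}\min(n_{E,v},n_{F,v})\le\frac{31}4H.
\]
We have $H>0$ because $j_E$ has a pole. This contradicts \eqref{eq:hypothesis} and proves the claim.

Consequently, some nontrivial $\Kbar$-linear combination $\Phi$ of the functions $z_E(P+T)z_F(Q+T')$ vanishes on $\Gamma\setminus\Pi$. The translates of $z_E$ have their poles at different points, so they are linearly independent, and the same holds for $z_F$. Their products are then linearly independent on $E\times F$, so $\Phi\ne0$. Since $\dv\Phi+3\Pi\ge0$, the divisor $\dv\Phi+4\Pi$ is effective and contains $\Pi$ as well as $\Gamma\setminus\Pi$. It is numerically equivalent to $4m^2\Theta$.
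\end{proof}

\section{Diagonal restrictions}\label{sec:diagonal}

We use Szpiro's inequality in its semistable form.

\begin{theorem}[{\cite{Szp90}, \cite[Thm~0.1]{PS00}}]\label{thm:szpiro}
Let $E/K$ be nonisotrivial and semistable, with $s$ places of bad reduction. If $\kappa$ is the inseparable degree of $j_E:B\to\mathbb P^1$, then
\[
 \sum_vn_{E,v}\le6\kappa\,\bigl(2g(B)-2+s\bigr).
\]
\end{theorem}

Let $\omega(N)$ be the number of distinct primes dividing $N$, and put $\rho=2^{\omega(N)+1}$. By the Chinese remainder theorem, there are at most $\rho$ square roots of $1$ modulo any divisor of $N$.

\begin{proposition}\label{prop:diagonal}
Let $g(B)\le b$ and $M=48(b+1)$. Let $E,F/K$ be nonisotrivial and semistable, with $j$-maps of the same inseparable degree $\kappa$. Let $N>M$ be prime to $p$, and let $\phi:E[N]\to F[N]$ be a $G_K$-isomorphism. Then there are a divisor $N_0\ge N/M$ of $N$, a unit $d\in(\Z/N_0\Z)^\times$, and a set of places $\Sigma$ such that the graph of $d^{-1}\phi|_{E[N_0]}$ is diagonal at every $v\in\Sigma$, and
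\begin{equation}\label{eq:mass}
 \sum_{v\in\Sigma}\min(n_{E,v},n_{F,v})\ge\frac{2H}{\rho M^3}.
\end{equation}
\end{proposition}

\begin{proof}
Fix a primitive $N$-th root of unity $\zeta\in k$. At a place $v$, choose $\sigma\in G_{K_v}$ with $\sigma(\pi^{1/N})=\zeta\pi^{1/N}$. If $E$ has good reduction at $v$, then $\sigma$ acts trivially on $E[N]$. Otherwise $\sigma(q^{1/N})=\zeta^{n_{E,v}}q^{1/N}$, because the units of $K_v$ are $N$-th powers. In the Tate basis $[\zeta],[q^{1/N}]$ of $E[N]$ we then have
\begin{equation}\label{eq:monodromy}
 \sigma-1=\begin{pmatrix}0&n_{E,v}\\0&0\end{pmatrix}.
\end{equation}
The same statements hold for $F$.

\smallskip\noindent\emph{Fixing the exponents.}
Both $j$-invariants are $\kappa$-th powers in $K$, so $\kappa$ divides every $n_{E,v}$ and $n_{F,v}$. Take whichever of the two curves has the minimal discriminant of larger degree, and let $s\ge1$ be the number of its bad places. Theorem~\ref{thm:szpiro} gives
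\[
 H\le12\kappa(2b-2+s)\le\kappa Ms/2.
\]
So at least $s/2$ of these places satisfy $n_{E,v}+n_{F,v}\le\kappa M$. At such a place, one of the two exponents is $\kappa$ times an integer in $[1,M]$, and hence is nonzero modulo $N$. By \eqref{eq:monodromy}, $\sigma$ acts nontrivially on $E[N]\simeq F[N]$, so both curves have bad reduction there. There are at most $M^2/2$ pairs of positive multiples of $\kappa$ with sum at most $\kappa M$. Therefore one pair $(n,n')$ occurs as $(n_{E,v},n_{F,v})$ on a set $\Sigma_0$ of at least $s/M^2$ places. Put $N_0=N/\gcd(n',N)$. Since $\kappa$ is prime to $N$, we have $N_0\ge N/M$.

\smallskip\noindent\emph{Fixing the slope.}
There is a unit $r$ modulo $N$ such that the Weil pairings satisfy $e_N(\phi P_1,\phi P_2)=e_N(P_1,P_2)^r$ for all $P_1,P_2\in E[N]$. For $v\in\Sigma_0$, write $\phi$ in the two Tate bases as
\[
 \begin{pmatrix}a_v&\beta_v\\c_v&d_v\end{pmatrix}.
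\]
On every Tate curve $e_N([\zeta],[q^{1/N}])=\zeta^{\pm1}$, with a sign that depends only on conventions \cite[Sec~8.8]{KM85}. So this matrix has determinant $r$, whatever $v$ is. The identity $\phi(\sigma-1)=(\sigma-1)\phi$ gives
\[
 c_vn\equiv c_vn'\equiv0,\qquad a_vn\equiv d_vn'\pmod N.
\]
It follows that $N_0\mid c_v$, that $d_v$ is a unit modulo $N_0$, and that
\[
 d_v^2\,n'\equiv(a_vd_v-\beta_vc_v)\,n\equiv rn\pmod N.
\]
Thus $d_v^2$ modulo $N_0$ is the same for all $v\in\Sigma_0$. Hence $d_v$ modulo $N_0$ takes a single value $d$ on a subset $\Sigma\subset\Sigma_0$ with $|\Sigma|\ge s/(\rho M^2)$. Since $\min(n,n')\ge\kappa$ and $\kappa s\ge2H/M$, we obtain \eqref{eq:mass}.

Finally, let $v\in\Sigma$ and $P=i[\zeta]+l[q^{1/N}]\in E[N_0]$. Then $N/N_0$ divides $i$ and $l$, so
\[
 \tau_{F,v}(\phi P)=\frac{c_vi+d_vl}{N}=\frac{dl}N=d\,\tau_{E,v}(P)\quad\text{in }\R/\Z.
\]
This says that the graph of $d^{-1}\phi|_{E[N_0]}$ is diagonal at $v$.
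\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

From now on $k$ is arbitrary.

\subsection{From divisors to isogenies}

\begin{lemma}\label{lem:zero}
Let $E,F$ be elliptic curves over $K$, let $N$ be prime to $p$, and let $\Gamma$ be the graph of a $G_K$-isomorphism $\psi:E[N]\to F[N]$. Suppose that $\Gamma$ lies on an effective divisor $D$ on $(E\times F)_{\Kbar}$ that is numerically equivalent to $e\Theta$. If $N^2>2e^2$, then $E$ and $F$ are isogenous over $K$.
\end{lemma}

\begin{proof}
Let $G$ be the group of transformations $X\mapsto\sigma X+\gamma$ of $(E\times F)(\Kbar)$, with $\sigma\in G_K$ and $\gamma\in\Gamma$. For every $g\in G$, the divisor $gD$ contains $\Gamma$ and is numerically equivalent to $e\Theta$. If an irreducible component $C$ of $D$ is not contained in some $gD$, then $|C\cap\Gamma|\le C\cdot gD=C\cdot e\Theta$. Were this so for every component, we would get
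\[
 N^2=|\Gamma|\le D\cdot e\Theta=2e^2.
\]
Hence some component of $D$ lies in every $gD$. The sum $Z$ of all such components is a $G$-invariant divisor with $0<Z\le D$. The fibers of the two projections are nef, so $Z$ has intersection number at most $e$ with each of them.

If $Z$ contained a fiber $\{P\}\times F$, it would contain the $N^2$ distinct translates of that fiber by $\Gamma$. This is impossible, since $Z\cdot(E\times\{0\})\le e<N^2$. So $Z$ is finite and flat over $E$, of some degree $c$ with $1\le c\le e<N$. For $P\in E(\Kbar)$, let $f(P)\in F(\Kbar)$ be the sum, with multiplicities, of the $c$ points that $Z$ cuts out on $\{P\}\times F$. Then $f:E_{\Kbar}\to F_{\Kbar}$ is a morphism, namely the map to $\operatorname{Pic}^c(F)\simeq F$ defined by $\mathcal O(Z)$. The $G$-invariance of $Z$ gives
\[
 f(\sigma P)=\sigma f(P),\qquad f(P+P_1)=f(P)+c\,\psi(P_1)\qquad(\sigma\in G_K,\ P_1\in E[N]).
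\]
Thus $f-f(0)$ is a $G_K$-invariant homomorphism. It equals $c\psi\neq0$ on $E[N]$, so it is an isogeny. By Galois descent it is defined over the perfect closure of $K$. Homomorphisms of abelian varieties descend along purely inseparable extensions \cite[Lem~1.2.1.2]{CCO14}, so it is defined over $K$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $E$ and $F$ are not isogenous over $K$, and that $\phi$ exists for some $N>M$ prime to $p$. We bound $N$.

If $p>1$, the relative Frobenius $E\to E^{(p)}$ is a $K$-isogeny that induces an isomorphism on $N$-torsion. The curve $E^{(p)}$ is semistable, with $j$-invariant $j_E^{\,p}$. After replacing one of the two curves by an iterated Frobenius twist, we may therefore assume that the two $j$-maps have the same inseparable degree.

The curves remain nonisotrivial and semistable over $\kbar(B)$, and the genus of the base is unchanged. Apply Proposition~\ref{prop:diagonal} over $\kbar(B)$ to obtain $N_0$, $d$ and $\Sigma$. Let $\Gamma$ be the graph of $\psi=d^{-1}\phi|_{E[N_0]}$. Of the two coprime odd integers $4\rho M^3+1$ and $4\rho M^3+3$, at least one is prime to $p$; call it $m$. Then \eqref{eq:mass} implies \eqref{eq:hypothesis}. By Theorem~\ref{thm:curve}, $\Gamma$ lies on an effective divisor numerically equivalent to $4m^2\Theta$.

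The map $\psi$ is a scalar multiple of a restriction of $\phi$, so it commutes with the whole group $G_K$. Lemma~\ref{lem:zero}, applied over $K$ with $e=4m^2$, gives $N_0^2\le32m^4$. Hence
\begin{equation}\label{eq:final}
 N\le MN_0\le\sqrt{32}\,M\,(4\rho M^3+3)^2\le100\rho^2M^7=400\cdot4^{\omega(N)}M^7.
\end{equation}
Since $4/\sqrt\ell<1$ for primes $\ell>13$, we have
\[
 \frac{4^{\omega(N)}}{\sqrt N}\le\prod_{\ell\le13}\frac4{\sqrt\ell}=\frac{4096}{\sqrt{30030}}<24.
\]
So \eqref{eq:final} gives $\sqrt N\le9600M^7$, and $N\le10^8M^{14}$.
\end{proof}

\begin{remark}\label{rem:exponent}
For a prime-power level, \eqref{eq:final} reads $N\le1600M^7$. In general $4^{\omega(N)}=O_\varepsilon(N^\varepsilon)$ for every $\varepsilon>0$, so a nonisogenous pair satisfies $N=O_\varepsilon\bigl((b+1)^{7+\varepsilon}\bigr)$.
\end{remark}

\end{document}
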